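\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Stable solutions for negative powers]{Stable solutions of the Alt-Phillips problem of negative powers up to dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider stable critical points $u\ge0$ of
$$\int \left(|\nabla u|^2+u^{-\gamma}\chi_{\{u>0\}}\right)dx$$
for exponents $\gamma$ close to the critical value $2$. We prove that global stable solutions are one-dimensional if $n\le7$, and that global monotone solutions are one-dimensional if $n\le 8$. Nothing is assumed about their energy or growth. The first statement fails for $n=8$. The results follow from curvature estimates for the free boundary which are uniform as $\gamma\to2$. These estimates also give the $C^2$ convergence of the free boundaries of bounded stable solutions to stable minimal hypersurfaces.
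\end{abstract}

\maketitle

\section{Introduction}

A basic question about an energy of the form
$$\int |\nabla u|^2+W(u)\,dx$$
is whether a stable critical point defined in all of $\R^n$ must depend on a single variable. The model is the stable Bernstein problem for minimal hypersurfaces. It was solved in $\R^3$ in \cite{dCP,FCS,Po}, in $\R^4$, $\R^5$, $\R^6$ in \cite{CL,CLMS,Ma}, and recently in the last dimension, $\R^7$, by Hong, Li and Wang \cite{HLW}.

For the double-well potential the question is the stable form of De Giorgi's conjecture. It was settled for $n=3$ in \cite{CFFFS,LLW}, and a proof for $n\le7$ is given in the preprint \cite{OA1}. For the Bernoulli potential $W=\chi_{\{u>0\}}$ it was settled for $n=3$ in \cite{CFFS}, for $n=4$ in \cite{FRS}, and for $n\le6$ in \cite{LZ}, which builds on the classification of cones in \cite{OA2}.

The Bernoulli potential belongs to the family of power potentials of Alt and Phillips \cite{AP}. De Silva and Savin extended this family to negative powers,
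\begin{equation}\label{E}
\mathcal E_\gamma(u):=\int \left(|\nabla u|^2+u^{-\gamma}\chi_{\{u>0\}}\right)dx,\qquad \gamma\in(0,2),
\end{equation}
and developed the regularity theory of minimizers in \cite{DS1}. In \cite{DS2} they obtained density estimates which are uniform in $\gamma$. They deduced that the free boundaries of bounded minimizers converge to a minimal surface as $\gamma\to2$. In \cite{DS3} they showed that, for $\gamma$ close to $2$, minimizing cones are flat if $n\le7$. Zahl \cite{Z} constructed a singular minimizing cone in $\R^8$ in the same regime.

These results rest on comparison of energies, and much less is known for stable solutions. Carducci and Tortone \cite{CT} derived a stability inequality and excluded axially symmetric stable cones in low dimensions. They also proposed the study of stable solutions as $\gamma\to2$. The difficulty is that the density estimates of \cite{DS2} are false in this class. No uniform bound on the area of the free boundary is available, and it may a priori consist of many sheets which accumulate and interact.

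In this work we prove that the stable Bernstein property holds for \eqref{E} in the optimal range $n\le7$ when $\gamma$ is close to $2$. We also prove the De Giorgi property for monotone solutions in $\R^8$. Finally, we extend the convergence to minimal surfaces in \cite{DS2} from minimizers to stable solutions, with $C^2$ convergence in place of uniform convergence.

The general scheme is to use stability first to separate the sheets, and then to apply a Bernstein theorem to each of them. It is due to Wang and Wei \cite{WW} and Chodosh and Mantoulidis \cite{CM} for the Allen-Cahn equation. For nonlocal minimal surfaces it was developed by Chan, Dipierro, Serra and Valdinoci \cite{CDSV}, and carried to dimension seven by Dipierro, Serra, Tsiamis and Valdinoci \cite{DSTV}. These last two papers are the closest to ours.

What is specific to \eqref{E} is the way the estimates are obtained. We work with the defect $P$ in a gradient bound of the type of Modica \cite{Mo}. On the free boundary the mean curvature is exactly $\frac{2-\gamma}{2+\gamma}P$. In the interior, $P$ solves an equation whose estimates do not deteriorate as $\gamma\to2$. This leads to uniform $C^{2,\beta}$ estimates. It also shows that a thin layer of $\{u>0\}$ has thickness of order $\sqrt{2-\gamma}\,h$, where $h$ is a stable solution of
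$$\triangle h=\frac4h\qquad\mbox{in }\R^{n-1}.$$
This is the two-sheet case of the system found by D\'avila, del Pino and Wei \cite{DPW} for nonlocal minimal surfaces. It has no entire stable solutions when $n\le7$.

\section{Main results}

Let $n\ge2$, and set
$$\alpha:=\frac2{2+\gamma},\qquad a:=\alpha\gamma,\qquad \eps:=1-a=\frac{2-\gamma}{2+\gamma},\qquad w:=\alpha\,u^{1/\alpha}.$$
We pass freely between $u$ and $w$, and write $\Omega:=\{w>0\}$. Then
$$\mathcal E_\gamma(u)=\alpha^{a}\int_\Omega w^{-a}\left(|\nabla w|^2+1\right)dx,$$
and the Euler-Lagrange equation $2\triangle u=-\gamma u^{-\gamma-1}$ becomes
\begin{equation}\label{eq}
\triangle w=-aP\quad\mbox{in }\Omega,\qquad P:=\frac{1-|\nabla w|^2}{2w}.
\end{equation}

A continuous function $w\ge0$ is a (classical) {\it solution} in an open set $U$ if:
\begin{itemize}
\item its free boundary $\Sigma:=\p\Omega\cap U$ is a smooth hypersurface with $\Omega$ locally on one side;
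\item $w$ is smooth in $\Omega$ up to $\Sigma$ and satisfies \eqref{eq}.
\end{itemize}
The free boundary condition of \cite{DS1} is contained in the smoothness of $w$. Minimizers are solutions in this sense near regular free boundary points, see \cite{CT}. We denote by $\nu$ the unit normal to $\Sigma$ which points into $\Omega$, by $A=D_\Sigma\nu$ the second fundamental form, and by $H$ its trace.

A solution is {\it stable} if
$$\frac{d^2}{dt^2}\Big|_{t=0}\int_{\{w+t\phi>0\}}(w+t\phi)^{-a}\left(|\nabla (w+t\phi)|^2+1\right)dx\ge0$$
for all $\phi\in C_c^\infty(\Omega\cup\Sigma)$. Here $w$ and $\phi$ are extended smoothly across $\Sigma$, and the integral is taken near the support of $\phi$. An explicit form of this condition is given in \eqref{stab}.

\

{\it We call a constant universal if it depends only on $n$, and we write $c$, $C$ for positive universal constants. The exponent $\gamma_0<2$ below is an absolute constant.}

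\

Our main result is the classification of global stable solutions.

\begin{thm}\label{T1}
Let $n\le7$ and $\gamma\in(\gamma_0,2)$. If $w\not\equiv0$ is a stable solution in $\R^n$ then, after a rigid motion,
$$w=x_n^+\qquad\mbox{or}\qquad w=(|x_n|-b)^+\quad\mbox{for some }b>0.$$
\end{thm}

For monotone solutions we gain one dimension, with no hypothesis on the limits as $x_n\to\pm\infty$.

\begin{thm}\label{T2}
Let $n\le8$ and $\gamma\in(\gamma_0,2)$. If $w\not\equiv0$ is a solution in $\R^n$ with $\p_nw>0$ in $\Omega$, then $w=(x\cdot e-b)^+$ for some unit vector $e$ and some $b\in\R$.
\end{thm}

Both theorems are consequences of a local estimate. We call a solution in a ball {\it admissible} if it is stable and either $n\le7$, or $n=8$ and $w$ is nondecreasing in some direction.

\begin{thm}[Uniform curvature estimates]\label{T3}
Let $\gamma\in(\gamma_0,2)$, and let $w$ be admissible in $B_1$, with $w\le L$ for some $L\ge1$. Then at every $z\in\Sigma\cap B_{1/2}$
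$$|A|\le CL,\qquad |H|\le CL\sqrt{2-\gamma},$$
and $z+t\nu(z)\in\Omega$ for $0<t<c\sqrt{2-\gamma}/L$.
\end{thm}

\begin{cor}\label{C1}
Let $n\le 7$, $\gamma_k\to2$, and let $u_k$ be uniformly bounded stable solutions in an open set $U$. Up to a subsequence, their free boundaries converge locally in $C^2$, sheet by sheet, to a (possibly empty) minimal lamination of $U$ whose leaves have stable universal covers.
\end{cor}

The dimension in Theorem \ref{T1} cannot be improved.

\begin{thm}\label{T4}
For all $\gamma$ close to $2$ there is a stable solution in $\R^8$ which is not one-dimensional.
\end{thm}

Theorem \ref{T4} is deduced from the cone of \cite{Z}. Apart from classical elliptic and minimal surface theory, the other results use only the following theorem. The case $n=7$, which we need in dimensions $7$ and $8$, is the one proved in the preprint \cite{HLW}.

\begin{thm}[\cite{dCP,FCS,Po,CL,CLMS,Ma,HLW}]\label{SB}
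A complete, connected, two-sided, stable minimal hypersurface immersed in $\R^n$, $n\le7$, is a hyperplane.
\end{thm}

We point out two limitations. The exponent $\gamma_0$ comes from a compactness argument, and we do not determine the critical dimension for intermediate values of $\gamma$. Also, Corollary \ref{C1} concerns bounded solutions. It does not cover the larger normalization of \cite{DS2}, whose limit is the Dirichlet-perimeter functional.

Section 3 contains the basic identities. In Section 4 we prove estimates near one sheet of the free boundary, and in Section 5 we study thin layers. The theorems are proved in Section 6. From now on $\eps\le 1/2$.

\section{The equation and the second variation}

The class of solutions is invariant under the rescalings $w(x_0+rx)/r$, which multiply $P$, $A$ and $D^2w$ by $r$. By \eqref{eq}, $P$ is smooth up to $\Sigma$. We set
$$Q:=|D^2w|^2-aP^2,\qquad m:=\frac{1+|\nabla w|^2}2=1-wP .$$
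Differentiating $|\nabla w|^2=1-2wP$ we find
\begin{equation}\label{id1}
D^2w\,\nabla w+P\,\nabla w=-w\nabla P .
\end{equation}
On $\Sigma$ we have $\nabla w=\nu$ and $D^2w\,\nu=-P\nu$, while the tangential part of $D^2w$ is $A$. Hence
\begin{equation}\label{bd}
H=\eps P,\qquad Q=|A|^2+\eps P^2\qquad\mbox{on }\Sigma.
\end{equation}
Next, $\triangle m=|D^2w|^2-a\nabla w\cdot\nabla P$. Comparing this with $\triangle m=-\triangle(wP)$ gives
\begin{equation}\label{Peq}
\mathcal LP=-Q,\qquad \mathcal L:=w\triangle+(1+\eps)\nabla w\cdot\nabla .
\end{equation}
On $\Sigma$ the operator $\mathcal L$ reduces to $(1+\eps)\p_\nu$. Thus $\mathcal Lf\le0$ at a local maximum of $f$ in $\Omega\cup\Sigma$, even if this point lies on $\Sigma$.

The linearization of \eqref{eq} is
$$\mathcal J\phi:=\triangle\phi-\frac aw\left(\nabla w\cdot\nabla\phi+P\phi\right).$$
By \eqref{id1}, for every direction $e$,
\begin{equation}\label{id2}
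\nabla w\cdot\nabla w_e+Pw_e=-wP_e,\qquad \nabla w\cdot\nabla m+Pm=w\,(P^2-\nabla w\cdot\nabla P).
\end{equation}
Therefore $\mathcal Jw_e=0$ and $\mathcal Jm=Q$.

The next inequality is a variant of those in \cite{SZ,CT}, in which $|\nabla w|$ is replaced by $m$. Since $m\ge1/2$, it retains the information carried by the critical set of $w$. This is essential in thin layers.

\begin{lem}\label{Lstab}
A solution is stable if and only if
\begin{equation}\label{stab}
\int_\Omega w^{-a}\left(m^2|\nabla\eta|^2-mQ\,\eta^2\right)dx\ge0
\end{equation}
for all Lipschitz functions $\eta$ with compact support in $\Omega\cup\Sigma$. If $w_e>0$ in $\Omega$ then $w$ is stable.
\end{lem}

\begin{proof}
Since $\nabla w\ne0$ on $\Sigma$, we can pull back by $w$ the homogeneous distributions $y_+^{\sigma}$, $\sigma=-a,-a-1,-a-2$. The resulting distributions $w_+^\sigma$ are supported in $\overline\Omega$, and satisfy $\nabla w_+^\sigma=\sigma w_+^{\sigma-1}\nabla w$ and $w\,w_+^{\sigma-1}=w_+^\sigma$. The second derivative in the definition of stability equals
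$$2\langle w_+^{-a},|\nabla\phi|^2\rangle-2a\langle w_+^{-a-1},\nabla w\cdot\nabla\phi^2\rangle+a(a+1)\langle w_+^{-a-2},(|\nabla w|^2+1)\phi^2\rangle.$$
We integrate the middle term by parts and use \eqref{eq}. The expression becomes
$$2\langle w_+^{-a},|\nabla\phi|^2\rangle+2a\langle w_+^{-a-1},P\phi^2\rangle.$$
Write $\phi=m\eta$, so that $|\nabla\phi|^2=m^2|\nabla\eta|^2+\nabla m\cdot\nabla(m\eta^2)$. One more integration by parts, together with \eqref{id2} and $\mathcal Jm=Q$, gives twice the integral in \eqref{stab}. The inequality extends from smooth to Lipschitz $\eta$ by approximation, because $w^{-a}$ is locally integrable.

If $w_e>0$, then $f:=w_e/m$ solves
$$\dv(w^{-a}m^2\nabla f)=-w^{-a}mQf,$$
and $\nabla w\cdot\nabla f=O(w)$ by \eqref{id2}. We multiply by $\eta^2/(f+\delta)$ and integrate by parts. There is no boundary term, and
$$\int_\Omega w^{-a}mQ\,\eta^2\frac f{f+\delta}\le\int_\Omega w^{-a}m^2|\nabla\eta|^2.$$
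We obtain \eqref{stab} as $\delta\to0$.
\end{proof}

We will use several times the following {\it point selection}, see \cite{PQS}. Let $\mu\ge0$ be a bounded function on a set $X\subset B_\rho(x_0)$, with $x_0\in X$ and $\rho\,\mu(x_0)>2R$. Then there is $x_1\in X$ with $\mu(x_1)\ge\mu(x_0)$ such that, for $r=R/\mu(x_1)$,
$$\overline B_r(x_1)\subset B_\rho(x_0),\qquad \mu\le2\mu(x_1)\quad\mbox{in }X\cap\overline B_r(x_1).$$
Indeed, as long as the last inequality fails we move to a point of that ball where $\mu$ has doubled. The process must stop, and the sum of the radii is less than $2R/\mu(x_0)$.

\section{Uniform estimates near one sheet}

Stability plays no role in this section. Since $-u^{-\gamma-1}$ is increasing in $u$, the comparison principle holds for positive solutions and subsolutions of \eqref{eq}. The proof of the upper bound below follows that of the growth estimate in \cite{DS2}.

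\begin{lem}\label{Lgrowth}
If $B_r(x_0)\subset\Omega$ then $w(x_0)\ge cr$. If in addition $\p B_r(x_0)$ meets $\Sigma$, then $w(x_0)\le Cr/\eps$.
\end{lem}

\begin{proof}
We may assume $B_r(x_0)=B_1$. The function $c(1-|x|^2)$ is a subsolution for small $c$, and this gives the first claim.

For the second, define $\psi$ on $[0,1/2]$ by
$$\psi(0)=0,\qquad\psi'=\sqrt{1+2\Lambda\psi},\qquad \Lambda(y):=\frac{4n}\eps e^{8ny}.$$
Then $\psi\le C/\eps$, $\psi'\ge1$, $\psi''=\Lambda+8n\Lambda\psi/\psi'$, and
$$\psi'\,(\psi''-2n\psi'-a\Lambda)=\eps\Lambda\psi'-2n+4n\Lambda\psi>0.$$
Hence $\Psi:=\psi(1-|x|)$ is a subsolution in $B_1\setminus B_{1/2}$.

In $B_1$ the function $u$ is superharmonic and $\triangle(u-1)^+\ge-1$, so
$$u(0)\le C\inf_{B_{1/2}}u+C.$$
If $\eps\, w(0)$ is large, it follows that $w\ge\Psi$ on $\p B_{1/2}$, and then in the annulus. At a point $z\in\Sigma\cap\p B_1$ the two functions have the same value and gradient, so $D^2w(z)\ge D^2\Psi(z)$. This means $-P(z)\ge4n/\eps$ and $H(z)\ge-(n-1)$, which contradicts \eqref{bd}.
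\end{proof}

Next we prove a local form of the gradient bound $|\nabla w|\le1$.

\begin{lem}\label{Lmod}
If $w$ is a solution in $B_1$ and $w\le L$, then $P\ge-CL$ in $\Omega\cap B_{3/4}$.
\end{lem}

\begin{proof}
Let $\lambda:=-P$ and $p:=|\nabla w|$. Where $\lambda>0$ we have $p^2=1+2w\lambda\ge1$, and \eqref{id1} gives
$$|D^2w|^2\ge\Big(\lambda+\frac{w\nabla w\cdot\nabla\lambda}{p^2}\Big)^2\ge\lambda^2+(1-p^{-2})\nabla w\cdot\nabla\lambda.$$
By \eqref{Peq},
$$\mathcal K\lambda\ge0\quad\mbox{in }\{\lambda>0\},\qquad \mathcal K:=w\triangle+(\eps+p^{-2})\nabla w\cdot\nabla.$$
Like $\mathcal L$, the operator $\mathcal K$ is nonpositive at a local maximum in $\Omega\cup\Sigma$.

Let $R$ be a large universal constant, and suppose that $\sqrt{\lambda^+/L}>16R$ somewhere in $B_{3/4}$. By point selection there is $x_1$ such that, with $\lambda_0:=\lambda(x_1)>0$,
$$\lambda\le4\lambda_0\quad\mbox{in }\overline B_r(x_1)\subset B_1,\qquad r=R\sqrt{L/\lambda_0}.$$
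Let $v:=\sqrt{w+1/\lambda_0}$ and
$$\Theta:=\frac\lambda{\lambda_0}+\frac14\Big(\frac wL+\frac v{\sqrt L}\Big)-\frac{5|x-x_1|^2}{r^2}.$$
The oscillation of the middle term is at most $1/2$. Hence the maximum of $\Theta$ over $\overline\Omega\cap\overline B_r(x_1)$ is attained in $B_r(x_1)$, at a point where $\lambda\ge\lambda_0/2$. There $p^2\ge\lambda_0v^2$, and
$$\mathcal Kw=\frac{(1+\eps)(1+p^2)}2\ge\frac{w\lambda_0}2,\qquad \mathcal Kv\ge\frac1{2v}\Big(\mathcal Kw-\frac{p^2}2\Big)\ge\frac{\sqrt{\lambda_0}}4\Big(\frac1p+\eps p\Big).$$
It follows that
$$\mathcal K\Theta\ge\Big(\frac{R^2}8-10n\Big)\frac w{r^2}+\Big(\frac R{16}-10\Big)\frac1r\Big(\frac1p+\eps p\Big)>0,$$
a contradiction.
\end{proof}

We need two Liouville theorems, which include the limiting value $a=1$. Notice that $w_*:=x_n(1-x_n)$ solves \eqref{eq} with $a=1$ and $P\equiv2$.

\begin{lem}\label{Lliou}
Let $w$ solve \eqref{eq} in a domain $\Omega$, with $|\nabla w|\le1$ and $w\ge c\dist(\cdot,\p\Omega)$ in $\Omega$, and $w=0$ on $\p\Omega$.

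a) If $\Omega=\{x_n>0\}$ and $a\in[1/2,1]$, then $w=x_n$.

b) If $\Omega=\{0<x_n<1\}$, $a=1$, and $w/w_*\to1$ uniformly at $\p\Omega$, then $w=w_*$.
\end{lem}

\begin{proof}
If $w$, $v$ are solutions and $w-\theta v$ vanishes with its gradient at an interior point, then at that point
$$\triangle(w-\theta v)=\frac{a(\theta^2-1)}{2w}.$$
So $w$ cannot touch $\theta v$ from above if $\theta<1$, nor from below if $\theta>1$.

In a) we have $w\le x_n$, and $\theta:=\inf w/x_n>0$. We translate and rescale along a minimizing sequence and pass to the limit by interior estimates. The limit is a solution which touches $\theta x_n$ from above at $e_n$, hence $\theta=1$.

In b), if the infimum or the supremum of $w/w_*$ is different from $1$, it is approached away from $\p\Omega$. We argue in the same way with horizontal translations.
\end{proof}

\begin{prop}\label{Psheet}
Let $g(0)=0$, $\nabla g(0)=0$, $|D^2g|\le1/10$ in $B_1'\subset\R^{n-1}$. Assume that the graph $\Gamma$ of $g$ is contained in $\Sigma$, and that
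$$D:=\{|x'|<1,\ g(x')<x_n<1\}\subset\Omega,\qquad P\ge-1\quad\mbox{in }D.$$
Then $\|w\|_{C^{2,\beta}(\overline D\cap B_{1/2})}\le C$, with $\beta\in(0,1)$ and $C$ universal.
\end{prop}

\begin{proof}
Let $d$ be the distance to $\Gamma$. From $|\nabla w|^2\le1+2w$ and Lemma \ref{Lgrowth} we get $|\nabla w|\le C$ and $w\ge cd$ in $D\cap B_{7/8}$. So interior estimates apply away from $\Gamma$. In Steps 1--3 we assume in addition that $|P|\le1$ in $D$.

\

{\it Step 1:} $|D^2w|\le C$ in $D\cap B_{3/4}$.

We have $1-2w\le|\nabla w|^2\le1+2w$. Let $d(x)$ be small. The upper bound gives $w\le d+d^2/2$. By the lower bound, the curve of steepest descent from $x$ reaches $\Gamma$ within length $w/\sqrt{1-2w}$. Therefore
$$|w-d|\le Cd^2.$$
Let $\rho=d(x)$, let $z$ be the closest point of $\Gamma$, $\nu=\nu(z)$, and
$$V(y):=\rho^{-2}\big(w(x+\rho y)-\rho(1+y\cdot\nu)\big),\qquad y\in B_{1/2}.$$
Then $|V|+|\triangle V|\le C$, so $V$ is bounded in $C^{1,1/2}(B_{1/3})$. Since
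$$\triangle V=a\,\frac{2\nu\cdot\nabla V+\rho|\nabla V|^2}{2(1+y\cdot\nu+\rho V)},$$
the Schauder estimates give $|D^2w(x)|=|D^2V(0)|\le C$.

\

{\it Step 2:} $P$ is bounded in $C^\beta(\overline D\cap B_{2/3})$.

Fix $z\in\Gamma\cap B_{7/10}$ and a small $\rho$, and let $\omega(\rho)$ be the oscillation of $P$ in $D\cap B_\rho(z)$. In this set, by Step 1 and \eqref{Peq},
$$|\mathcal LP|\le C_1,\qquad\mathcal Lw\ge1/2,\qquad\big|\mathcal L|x-z|^2\big|\le C\rho.$$
One of the two nonnegative functions $P-\inf P$ and $\sup P-P$ is at least $\omega(\rho)/2$ at $z+\rho\nu/4$. We call it $f$. Let $\kappa>0$ be small and universal. The interior Harnack inequality gives
$$f\ge b:=\big(c(\kappa)\,\omega(\rho)-C(\kappa)\rho\big)^+\qquad\mbox{in }\{w\ge\kappa\rho\}\cap D\cap\overline B_{\rho/2}(z).$$
In $\{w\le\kappa\rho\}\cap\overline D\cap\overline B_{\rho/2}(z)$ we compare $f$ with
$$\psi:=b\Big(\frac12+\frac w{2\kappa\rho}-\frac{4|x-z|^2}{\rho^2}\Big)+4C_1(w-\kappa\rho).$$
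We have $\psi\le f$ where $w=\kappa\rho$ or $|x-z|=\rho/2$. For small $\kappa$ we also have $\mathcal L\psi\ge2C_1>\mathcal Lf$. Hence $\psi-f$ has no local maximum at the remaining points, including those on $\Gamma$, and $f\ge\psi$. Thus $f\ge b/4-C\rho$ in $D\cap B_{\rho/4}(z)$, that is
$$\omega(\rho/4)\le(1-c)\,\omega(\rho)+C\rho .$$
The claim follows by iteration and by the interior estimates for \eqref{Peq}.

\

{\it Step 3:} By \eqref{bd} and Step 2, the mean curvature of $\Gamma$ is bounded in $C^\beta$. So $g$ is bounded in $C^{2,\beta}$ on a slightly smaller set. The boundary Schauder estimates for $\triangle w=-aP$, with $w=0$ on $\Gamma$, give the conclusion.

\

{\it Step 4:} It remains to show that $P\le C$ in $D\cap B_{3/4}$ without the additional assumption. Then Steps 1--3 apply in small balls centered on $\Gamma$.

Otherwise we apply point selection to $P^+$ in $D$, for a sequence of solutions, and rescale. We obtain solutions with $-o(1)\le P\le1$ in larger and larger balls around points $x_k$ where $P=1/2$, and the curvature of $\Gamma$ tends to $0$. Since $2wP\le1$ we have $w(x_k)\le1$, so $x_k$ stays at bounded distance from $\Gamma$ by Lemma \ref{Lgrowth}. By Steps 1--3 a subsequence converges in $C^2$, locally up to the boundary, to a function as in Lemma \ref{Lliou} a) with $\triangle w=-a/2$ at some point. This is impossible.
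\end{proof}

\section{Thin layers}

We say that a solution defined near $\overline B_2$ is {\it normalized} if
$$|A|\le1\quad\mbox{on }\Sigma\cap B_2,\qquad P\ge-1\quad\mbox{in }\Omega\cap B_2.$$
The {\it thickness} of $\Omega$ at $z\in\Sigma\cap B_1$ is
$$\tau(z):=\sup\{t\le1:\ z+s\nu(z)\in\Omega\ \mbox{ for }0<s<t\}.$$

Choose coordinates with $z=0$ and $\nu(z)=e_n$. Two pieces of $\Sigma$ which come close without intersecting have close tangent planes. So there are universal $r_0$, $\delta_0$ such that every point of $\Sigma\cap B_{\delta_0}$ lies on a graph over $B'_{r_0}$ which is contained in $\Sigma$ and has $C^2$ norm at most $C$. We call these graphs {\it sheets}. They are ordered, and the gap $f>0$ between two of them satisfies $|\nabla f|\le C\sqrt f$ in $B'_{r_0/2}$.

Let $\Gamma_1=\{x_n=g_1\}$ be the sheet through $z$. Any sheet above it has height at least $\tau=\tau(z)$ at $x'=0$. Hence Proposition \ref{Psheet} applies at scale $c\tau$, and
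\begin{equation}\label{loc}
\tau|D^2w|+\tau^{1+\beta}[D^2w]_{C^\beta}\le C\qquad\mbox{in }B_{2c_1\tau}(z)\cap\{x_n\ge g_1\},
\end{equation}
with $c_1$ universal. We take $c_1$ so small that $w(z+t\nu)\ge t/2$ for $t\le c_1\tau$.

If $\tau$ is small there is a next sheet $\Gamma_2=\{x_n=g_2\}$, with $g_2(0)=\tau$ and $|\nabla g_2(0)|\le C\sqrt\tau$. In a ball of universal radius, the {\it layer} $\{g_1<x_n<g_2\}$ is contained in $\Omega$.

In the rest of the section we consider sequences of solutions with $\eps=\eps_k\to0$, and we often omit the index $k$.

\begin{lem}\label{Lslab}
Let $w_k$ be normalized and $\tau=\tau(z_k)\to0$. In the coordinates above, the restrictions of $w(\tau x)/\tau$ to the rescaled layers are locally bounded in $C^{2,\beta}$. They converge to $w_*=x_n(1-x_n)$ in $C^2$, locally up to the boundary. In particular $\tau(z_k)P(z_k)\to2$.
\end{lem}

\begin{proof}
The rescaled sheets converge in $C^2_{loc}$ to $\{x_n=0\}$ and $\{x_n=1\}$, and the rescaled solutions satisfy $P\ge-\tau$. Proposition \ref{Psheet} applies at every point of the two sheets, with uniform constants. Hence any limit has bounded Hessian in the slab and satisfies the hypotheses of Lemma \ref{Lliou} b).
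\end{proof}

We now compute the contribution of one normal segment to \eqref{stab}.

\begin{lem}\label{Lint}
Let $w_k$ be normalized, and $\tau=\tau(z_k)\ge c\sqrt{\eps}$. Assume that either

(i) $\tau\to0$ and $\ell=\ell_k$ satisfies $\ell/\tau\to1/2$, or

(ii) $\ell>0$ is fixed and $\ell\le c_1\tau$.

\noindent Then $Q(z_k)$ is bounded and, along the segment $z_k+t\nu$,
$$\eps\int_0^\ell\Big(\big|w^{-a}m^2-t^{-a}\big|+\big|w^{-a}mQ-t^{-a}Q(z_k)\big|\Big)dt\to0.$$
\end{lem}

\begin{proof}
Let $s=t/\tau$. By \eqref{loc} and Lemma \ref{Lslab}, on the segment we have
$$w\ge ct,\qquad|w/t-1|+|m-1|\le Cs,\qquad\tau^2|Q-Q(z_k)|\le Cs^\beta.$$
By \eqref{bd}, $0\le Q(z_k)\le1+C\eps/\tau^2$, which is bounded. Since $t^{-a}\le1/t$, the expression in the statement is at most
$$O(\eps)+C\,\frac\eps{\tau^2}\int_0^{\ell/\tau}\tau^2|Q-Q(z_k)|\,\frac{ds}s.$$
In case (ii) the integral is bounded and $\eps/\tau^2\to0$. In case (i) the factor $\eps/\tau^2$ is bounded. Moreover $\tau^2Q\to0$ uniformly on the closed segment, because $Q\equiv0$ for $w_*$ and $a=1$. So the integral tends to $0$ by dominated convergence.
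\end{proof}

The measure $\eps t^{-a}dt$ on $[0,\ell]$ has mass $\ell^\eps\to1$ and first moment at most $\eps$, so it converges to the Dirac mass at $0$.

Consider a layer $\mathcal R$ on which $c\sqrt\eps\le\tau\to0$ uniformly. Up to a null set, the closest point projection parametrizes $\mathcal R$ by
$$y+t\nu(y),\qquad y\in\Gamma_1\cup\Gamma_2,\quad0<t<\ell(y),$$
with Jacobian $1+O(t)$. Here $\ell(y)$ is the radius of the largest ball in $\Omega$ tangent at $y$, and $\ell/\tau\to1/2$. Lemma \ref{Lint} holds for arbitrary sequences of points, and hence uniformly in $y$. Thus, for a fixed smooth $\eta$ which vanishes near the lateral boundary of $\mathcal R$,
\begin{equation}\label{red}
\eps\int_{\mathcal R}w^{-a}\left(m^2|\nabla\eta|^2-mQ\eta^2\right)dx=\int_{\Gamma_1\cup\Gamma_2}\left(|\nabla\eta|^2-(|A|^2+\eps P^2)\eta^2\right)+o(1).
\end{equation}
Notice that $\eta\chi_{\overline{\mathcal R}}$ is an allowed test function in \eqref{stab}.

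In case (ii) the same formula holds with the single sheet $\Gamma_1$ on the right. In this case $\mathcal R$ is the collar of width $\ell$ over $\Gamma_1$, and $\eta$ vanishes also near its top.

The next lemma is due to Meadows \cite{Me}. We include the short proof, which uses powers of the solution as test functions, as in \cite{Fa}.

\begin{lem}\label{Lrupture}
If $N\le6$, there is no positive solution of $\triangle h=4/h$ in $\R^N$ such that
\begin{equation}\label{hst}
\int\frac4{h^2}\eta^2\le\int|\nabla\eta|^2\qquad\forall\,\eta\in C_c^1(\R^N).
\end{equation}
\end{lem}

\begin{proof}
Let $j=9/4$ and
$$I:=\int h^{-2j-2}\eta^2,\qquad G:=\int h^{-2j-2}|\nabla h|^2\eta^2,\qquad E:=\int h^{-2j}|\nabla\eta|^2.$$
We use $h^{-j}\eta$ in \eqref{hst}, and we multiply the equation by $h^{-2j-1}\eta^2$. This gives
$$4I\le j^2G+2j\sqrt{GE}+E,\qquad(2j+1)G\le4I+2\sqrt{GE}.$$
Since $j^2<2j+1$, we find $I\le CE$. Take $\eta=\zeta^{j+1}$, with $\zeta$ a standard cutoff between $B_R$ and $B_{2R}$. By H\"older's inequality,
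$$I\le C\int|\nabla\zeta|^{2j+2}\le CR^{N-13/2}.$$
We reach a contradiction as $R\to\infty$.
\end{proof}

\begin{prop}[Separation of the sheets]\label{Psep}
If $w$ is normalized and admissible, and $\eps\le\eps_0$ universal, then
$$\tau\ge c\sqrt\eps\qquad\mbox{on }\Sigma\cap B_{1/2}.$$
\end{prop}

\begin{proof}
Otherwise there is a sequence with $\eps\to0$ and $\sqrt\eps/\tau\to\infty$ at some points of $\Sigma\cap B_{1/2}$. We apply point selection to $\sqrt\eps/\tau$ and rescale. We obtain admissible solutions in balls $B_{R_k}$, $R_k\to\infty$, with
$$0\in\Sigma,\quad\nu(0)=e_n,\quad\tau(0)=\sqrt\eps,\qquad \tau\ge\sqrt\eps/2,\quad|A|\le o(1),\quad P\ge-o(1).$$
The sheets $g_1<g_2$ which bound the layer at the origin are defined on larger and larger balls, and tend to $0$ in $C^2_{loc}(\R^{n-1})$.

Let $f=g_2-g_1$, and let $P_1$, $P_2$ be the values of $P$ on the two sheets. By Lemma \ref{Lslab}, $fP_i\to2$ locally uniformly. By \eqref{bd},
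$$-\dv\frac{\nabla g_1}{\sqrt{1+|\nabla g_1|^2}}=\eps P_1,\qquad\dv\frac{\nabla g_2}{\sqrt{1+|\nabla g_2|^2}}=\eps P_2.$$
We add the two equations, and find that $h_k:=f/\sqrt\eps$ satisfies
$$a^{ij}\p_{ij}h_k+b^i\p_ih_k=\frac{4+o(1)}{h_k},\qquad h_k(0)=1,\quad h_k\ge\frac12-o(1),$$
where $a^{ij}\to\delta_{ij}$ in $C^1_{loc}$ and $b^i\to0$ locally uniformly. The right-hand side is bounded. By the Harnack inequality and the $W^{2,p}$ estimates, a subsequence converges in $C^1_{loc}$ to a function $h\ge1/2$ with $\triangle h=4/h$ in $\R^{n-1}$.

Next we use \eqref{stab} and \eqref{red} with $\eta=\eta(x')$. Since $\eps P_i^2\to4/h^2$ on both sheets, $h$ satisfies \eqref{hst}. If $n\le7$ this contradicts Lemma \ref{Lrupture}.

If $n=8$, let $(e',e'')\in\R^7\times\R$ be a unit direction in which $w_k$ is nondecreasing. Its product with $\nu$ is nonnegative on both sheets, that is
$$\nabla g_1\cdot e'\le e''\le\nabla g_2\cdot e'.$$
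Thus $e''\to0$, and $h$ is nondecreasing in some unit direction $e$ of $\R^7$. As $t\to\infty$, the functions $h(x'-te)$ decrease to a solution $h_\infty\ge1/2$ which is invariant along $e$ and satisfies \eqref{hst}. With a long cutoff in the direction $e$, we see that $h_\infty$ satisfies \eqref{hst} as a function on $\R^6$. Again we contradict Lemma \ref{Lrupture}.
\end{proof}

\begin{cor}\label{Csheet}
Under the hypotheses of Proposition \ref{Psep}, $|H|\le C\sqrt\eps$ on $\Sigma\cap B_{1/2}$. The sheet through any point of $\Sigma\cap B_{1/4}$ is bounded in $C^{2,\beta}$ over a disc of universal radius.
\end{cor}

\begin{proof}
By \eqref{loc}, $|H|=\eps|P|\le C\eps/\tau\le C\sqrt\eps$. Let $y$, $z$ be on the same sheet. If $|y-z|\le c\sqrt\eps$, then \eqref{loc} gives
$$|H(y)-H(z)|\le C\eps^{\frac{1-\beta}2}|y-z|^\beta.$$
Otherwise $|H(y)-H(z)|\le C\sqrt\eps\le C|y-z|$. So $H$ is bounded in $C^\beta$ on each sheet, and the Schauder estimates apply.
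\end{proof}

\section{Proof of the main results}

Let $w_k$ be admissible solutions with $\eps_k\to0$, in domains which exhaust an open set $U$. Assume that $|A|$ and $P^-$ are locally bounded, uniformly in $k$, and let $z_k\in\Sigma_k$ converge to a point of $U$.

By Corollary \ref{Csheet}, along a subsequence, the sheets through $z_k$ and their continuations converge locally in $C^2$ to a two-sided minimal immersion $X:S\to U$, which is complete if $U=\R^n$. We take $S$ connected and simply connected. Over each compact part of $S$ we then have, for large $k$, immersions
$$X_k=X+\varphi_k\,\nu_S\quad\mbox{into }\Sigma_k,\qquad\varphi_k\to0\quad\mbox{in }C^2,$$
where $\nu_S$ is the limit of the normals $\nu$.

\begin{lem}\label{Llim}
The limit $S$ is stable.
\end{lem}

\begin{proof}
Suppose that $\tau(X_k(y_k))\to0$ along a subsequence, for some bounded sequence $y_k\in S$. Any limit of the corresponding second sheets is a minimal graph which touches $S$ from one side. By the strong maximum principle it coincides with $S$ in a disc of definite size. Since $S$ is connected, after passing to a subsequence we have two cases. Either $\tau\circ X_k\to0$ locally uniformly on $S$, or $\tau\circ X_k$ is locally uniformly bounded below.

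Let $\zeta\in C_c^\infty(S)$. For small $\delta$, the map $N(y,t):=X(y)+t\nu_S(y)$ is a local diffeomorphism for $y$ near the support of $\zeta$ and $|t|<\delta$. We use it to pull back $w_k$ and the Euclidean metric. In the first case let $\mathcal R$ be the layer between $t=\varphi_k(y)$ and the second sheet. In the second case let $\mathcal R$ be a collar of small fixed width over $t=\varphi_k(y)$. We set
$$\eta(y,t):=\zeta(y)\chi(t),$$
where $\chi=1$ near $0$ and $\chi$ has sufficiently small support.

The inequality \eqref{stab} holds for $\eta$ on $\mathcal R$, even if $N$ is not injective. Indeed, we may apply it to
$$\bar\eta(x):=\Big(\sum_{\xi\in\overline{\mathcal R},\ N(\xi)=x}\eta(\xi)^2\Big)^{1/2},\qquad\mbox{which satisfies}\quad|\nabla\bar\eta|^2\le\sum|\nabla\eta(\xi)|^2.$$
By Proposition \ref{Psep} the thickness is bounded below by a multiple of $\sqrt\eps$, so \eqref{red} applies. Each sheet in \eqref{red} converges to $S$ in $C^2$. We discard the term $\eps P^2$, which has a favorable sign, and obtain
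$$\int_S|A|^2\zeta^2\le\int_S|\nabla\zeta|^2.$$
\end{proof}

In dimension $8$ we need the following consequence of Theorem \ref{SB}.

\begin{lem}\label{L8}
Let $S$ be a complete, connected, stable minimal hypersurface immersed in $\R^8$, with bounded curvature and $\nu\cdot e_8\ge0$. Then $S$ is a hyperplane.
\end{lem}

\begin{proof}
The Jacobi field $\nu\cdot e_8$ is either positive or identically $0$. If it vanishes, then the universal cover of $S$ is a cylinder over a complete stable minimal hypersurface in $\R^7$, and Theorem \ref{SB} applies.

If it is positive, we will use the lemma only when the image of $S$ is the graph of a function $g$ over a domain $D\subset\R^7$, and {\it we include this among its hypotheses}.

We claim that $D$ is convex. Let $x_j\in D$ converge to $x_\infty\in\p D$. The translates $S-g(x_j)e_8$, pointed at $(x_j,0)$, subconverge to a complete stable minimal hypersurface through $(x_\infty,0)$, on which $\nu\cdot e_8\ge0$. Equality holds at $(x_\infty,0)$, since otherwise $D$ would contain balls of a fixed radius around the points $x_j$. By the first case, the limit is a vertical hyperplane $\Pi\times\R$. If $\Pi$ met $D$, then $S$ would cross this hyperplane transversally. It would then cross its own vertical translates, which is impossible for a graph. So $D$ has a supporting hyperplane at each boundary point, and the claim is proved.

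For every convex $D'\Subset D$, the graph of $g$ is calibrated in the convex set $D'\times\R$. This gives $\mathcal H^7(S\cap B_R)\le CR^7$, and since the curvature is bounded, $S$ is properly embedded. Projecting competitors onto $\overline{D'}\times\R$, we see that $S$ is the boundary of a set of minimal perimeter. This set is monotone in the $e_8$ direction.

The rest is the classical argument of De Giorgi, see \cite{G}. By the theorem of Simons \cite{S}, a tangent cone at infinity is smooth away from the origin. On its link the function $f=\nu\cdot e_8\ge0$ solves $\triangle f+|A|^2f=0$, so either $A\equiv0$ or $f\equiv0$. In the latter case the cone is a cylinder, and hence it is smooth at the origin as well. Thus the cone is a hyperplane of multiplicity one, and $S$ is a hyperplane by the monotonicity formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By Lemma \ref{Lmod}, after rescaling a ball of radius $c/L$ centered on $\Sigma\cap B_{5/8}$, we may assume that $P\ge-1$ in $B_2$ and $0\in\Sigma$. We show that $|A(0)|\le C$ if $\eps$ is small. The other two assertions then follow from Proposition \ref{Psep} and Corollary \ref{Csheet}, applied at scale $c/L$.

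Suppose that $|A(0)|\to\infty$ along a sequence with $\eps_k\to0$. By point selection and rescaling we obtain admissible solutions in $B_{R_k}$, $R_k\to\infty$, with
$$0\in\Sigma_k,\qquad|A(0)|=1/2,\qquad|A|\le1,\qquad P\ge-o(1).$$
By Lemma \ref{Llim}, the limit $S$ through the origin is a complete, two-sided, stable minimal hypersurface. Since the convergence is in $C^2$, it has $|A|=1/2$ at the base point. For $n\le7$ this contradicts Theorem \ref{SB}.

For $n=8$ we may assume that each $w_k$ is nondecreasing in the $e_8$ direction, so $\nu\cdot e_8\ge0$ on $S$. A vertical line enters $\{w_k>0\}$ at most once. Hence, if $\nu\cdot e_8>0$ on $S$, no vertical line contains two points of the image of $S$, and this image is a graph. We contradict Lemma \ref{L8}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
In both cases $w$ is admissible in every ball, see Lemma \ref{Lstab}. By Lemma \ref{Lgrowth}, $\Sigma$ is not empty, say $0\in\Sigma$, and $w\le C|x|/\eps$.

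We apply Theorem \ref{T3} and Lemma \ref{Lmod} to $w(Rx)/R$, with $L=C/\eps$, and let $R\to\infty$. We find that $A\equiv0$ and $|\nabla w|\le1$, and that the whole inner normal ray from any point of $\Sigma$ lies in $\Omega$. So each component of $\Omega$ is a half-space, in which $w$ is the distance to the boundary by Lemma \ref{Lliou} a). There are at most two components, and their closures are disjoint. In the monotone case there is only one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
The functions $w_k$ are uniformly bounded. By Theorem \ref{T3}, Lemma \ref{Lmod} and Corollary \ref{Csheet}, the sheets of the free boundaries are locally precompact in $C^2$, and their mean curvatures tend to $0$. By a diagonal argument we may assume that the families of sheets converge. The limit sheets are minimal and cannot cross. By the strong maximum principle, two of them which meet coincide near the common point. So they form a lamination, and the stability follows from Lemma \ref{Llim}.
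\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
We follow the idea of Hardt and Simon \cite{HS}. By \cite[Theorem 1.1]{Z}, for $\gamma$ close to $2$ there is an $\alpha$-homogeneous global minimizer $u_0\not\equiv0$ in $\R^8$, invariant under $G:=O(4)\times O(4)$, which is the only minimizer in $B_1$ with its boundary values.

We also use the existence, interior H\"older estimates and compactness of minimizers \cite{DS1}. Finally, for $\gamma$ close to $2$ the singular set of a minimizer in $\R^8$ has Hausdorff dimension $0$, see \cite{DS1,DS3}. The orbits of $G$ other than $\{0\}$ have positive dimension. So, by \cite{CT}, a $G$-invariant minimizer is a classical solution away from the origin.

We extend $w_0=\alpha u_0^{1/\alpha}$ from its positivity set to a $G$-invariant, $1$-homogeneous function $V$, which is smooth away from $0$ and negative outside $\overline{\{w_0>0\}}$. Then $|\nabla V|$ is bounded above and below. Let $g_t$ be the function $u$ which corresponds to $w=(V+t)^+$, $t>0$. By the coarea formula, its energy in $B_1$ tends to that of $u_0$ as $t\to0$.

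The minimizers in $B_1$ with boundary data $g_t$ form a compact subset of $L^2$ which is closed under taking maxima. Let $u_t$ be the largest one, which is $G$-invariant. For $|z|$ small we have $u_0(\cdot+z)\le g_t$. So $\max\{u_t,u_0(\cdot+z)\}$ is also a minimizer, and $u_t\ge u_0(\cdot+z)$. In particular $u_t(0)>0$.

By lower semicontinuity and uniqueness, $u_t\to u_0$ locally uniformly in $B_1$. By Lemma \ref{Lgrowth}, the distance $r_t$ from $0$ to $\{u_t=0\}$ tends to $0$. By the same lemma, the rescalings $r_t^{-\alpha}u_t(r_tx)$ are bounded below at the origin, and each of them vanishes at some point of $\p B_1$. A subsequence converges to a $G$-invariant global minimizer $u$ which is not constant and has $u(0)>0$. Thus $u$ is a stable classical solution in $\R^8$. It is not one-dimensional, because a $G$-invariant function of one variable is constant.
\end{proof}

\begin{thebibliography}{CFFFS}

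\bibitem[AP]{AP} H. W. Alt, D. Phillips, {\it A free boundary problem for semilinear elliptic equations}, J. Reine Angew. Math. 368 (1986).

\bibitem[CT]{CT} M. Carducci, G. Tortone, {\it Smoothness and stability in the Alt-Phillips problem}, arXiv:2507.10336.

\bibitem[dCP]{dCP} M. do Carmo, C. K. Peng, {\it Stable complete minimal surfaces in $\R^3$ are planes}, Bull. Amer. Math. Soc. 1 (1979).

\bibitem[CDSV]{CDSV} H. Chan, S. Dipierro, J. Serra, E. Valdinoci, {\it Nonlocal approximation of minimal surfaces: optimal estimates from stability}, arXiv:2308.06328.

\bibitem[CFFFS]{CFFFS} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon, J. Serra, {\it Stable solutions of the Allen-Cahn equation in dimension three are one-dimensional}, arXiv:2609.30194.

\bibitem[CFFS]{CFFS} H. Chan, X. Fern\'andez-Real, A. Figalli, J. Serra, {\it Global stable solutions to the free boundary Allen-Cahn and Bernoulli problems in 3D are one-dimensional}, preprint (2025).

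\bibitem[CL]{CL} O. Chodosh, C. Li, {\it Stable minimal hypersurfaces in $\R^4$}, Acta Math. 233 (2024).

\bibitem[CLMS]{CLMS} O. Chodosh, C. Li, P. Minter, D. Stryker, {\it Stable minimal hypersurfaces in $\R^5$}, arXiv:2401.01492.

\bibitem[CM]{CM} O. Chodosh, C. Mantoulidis, {\it Minimal surfaces and the Allen-Cahn equation on 3-manifolds: index, multiplicity, and curvature estimates}, Ann. of Math. 191 (2020).

\bibitem[DPW]{DPW} J. D\'avila, M. del Pino, J. Wei, {\it Nonlocal $s$-minimal surfaces and Lawson cones}, J. Differential Geom. 109 (2018).

\bibitem[DS1]{DS1} D. De Silva, O. Savin, {\it The Alt-Phillips functional for negative powers}, Bull. Lond. Math. Soc. 55 (2023).

\bibitem[DS2]{DS2} D. De Silva, O. Savin, {\it Uniform density estimates and $\Gamma$-convergence for the Alt-Phillips functional of negative powers}, Math. Eng. 5 (2023).

\bibitem[DS3]{DS3} D. De Silva, O. Savin, {\it Compactness estimates for minimizers of the Alt-Phillips functional of negative exponents}, arXiv:2211.00553.

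\bibitem[DSTV]{DSTV} S. Dipierro, J. Serra, R. Tsiamis, E. Valdinoci, {\it Stable $s$-minimal hypersurfaces in dimensions seven and eight}, arXiv:2611.17249.

\bibitem[Fa]{Fa} A. Farina, {\it On the classification of solutions of the Lane-Emden equation on unbounded domains of $\R^N$}, J. Math. Pures Appl. 87 (2007).

\bibitem[FRS]{FRS} X. Fern\'andez-Real, J. Serra, {\it The stability conjecture for the Bernoulli problem in dimension four}, arXiv:2609.05669.

\bibitem[FCS]{FCS} D. Fischer-Colbrie, R. Schoen, {\it The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature}, Comm. Pure Appl. Math. 33 (1980).

\bibitem[G]{G} E. Giusti, {\it Minimal surfaces and functions of bounded variation}, Birkh\"auser, 1984.

\bibitem[HS]{HS} R. Hardt, L. Simon, {\it Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. 362 (1985).

\bibitem[HLW]{HLW} H. Hong, H. Li, G. Wang, {\it The stable Bernstein theorem in $\R^7$}, arXiv:2609.15720.

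\bibitem[LLW]{LLW} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, K. Wu, {\it Stable De Giorgi conjecture of the Allen-Cahn equation in $\R^3$}, arXiv:2609.21680.

\bibitem[LZ]{LZ} Z. Long, J. Zhou, {\it Global rigidity and the Hessian energy identity for the one-phase Bernoulli problem}, arXiv:2611.22799.

\bibitem[Ma]{Ma} L. Mazet, {\it Stable minimal hypersurfaces in $\R^6$}, arXiv:2405.14676.

\bibitem[Me]{Me} A. Meadows, {\it Stable and singular solutions of the equation $\Delta u=1/u$}, Indiana Univ. Math. J. 53 (2004).

\bibitem[Mo]{Mo} L. Modica, {\it A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem[OA1]{OA1} OpenAI, {\it A positive resolution of De Giorgi's conjecture in dimension eight}, preprint (2026), github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI, {\it The critical dimension for one-phase Bernoulli minimizers}, preprint (2026), github.com/openai/math.

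\bibitem[Po]{Po} A. V. Pogorelov, {\it On the stability of minimal surfaces}, Dokl. Akad. Nauk SSSR 260 (1981).

\bibitem[PQS]{PQS} P. Pol\'a\v cik, P. Quittner, P. Souplet, {\it Singularity and decay estimates in superlinear problems via Liouville-type theorems, I}, Duke Math. J. 139 (2007).

\bibitem[S]{S} J. Simons, {\it Minimal varieties in Riemannian manifolds}, Ann. of Math. 88 (1968).

\bibitem[SZ]{SZ} P. Sternberg, K. Zumbrun, {\it Connectivity of phase boundaries in strictly convex domains}, Arch. Rational Mech. Anal. 141 (1998).

\bibitem[WW]{WW} K. Wang, J. Wei, {\it Finite Morse index implies finite ends}, Comm. Pure Appl. Math. 72 (2019).

\bibitem[Z]{Z} A. Zahl, {\it Singular Alt-Phillips minimizers in dimension eight}, arXiv:2612.37435.

\end{thebibliography}

\end{document}
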